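# Hydrodynamic limits of the broken-bond crystal surface model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two continuum limits predicted for integer-valued crystal surfaces that evolve by Arrhenius hopping of atoms. In the rough scaling, the discrete Gaussian model with evaporation and deposition converges to the exponential equation $\partial_th=\Delta e^{-b\Delta h}-\kappa e^{-b\Delta h}+\rho$. This holds in every dimension, at every temperature, for all times and for all $L^2$ initial profiles. In the smooth scaling, the one-dimensional model with a general convex potential, including the solid-on-solid model, converges to the surface diffusion equation of Krug, Dobbs and Majaniemi.

## 1. Introduction

### The model

Let $\Lambda=(\mathbb Z/N\mathbb Z)^d$ and $\beta>0$. Let $V:\mathbb Z\to[0,\infty)$ be even and convex, with $V(0)=0<V(1)$. For a surface $\eta\in\mathbb Z^\Lambda$ put
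$$H(\eta)=\sum_{\{x,y\}:\,x\sim y}V(\eta_x-\eta_y),\qquad r_x(\eta)=e^{-\beta[H(\eta-e_x)-H(\eta)]},$$
where $e_x$ is the indicator of $x$. Thus $r_x$ is the rate at which the top atom at $x$ breaks its bonds. Fix $\kappa,\rho\ge0$. In macroscopic time, the process $\eta(t)$, with generator $\mathcal L$, makes the following jumps:

- hopping, $\eta\to\eta-e_x+e_y$, at rate $N^4r_x$ for each neighbour $y$ of $x$;
- evaporation, $\eta\to\eta-e_x$, at rate $\kappa N^2r_x$;
- deposition, $\eta\to\eta+e_x$, at rate $\rho N^2$.

For $\kappa=\rho=0$ this is the model of [KDM, MW], up to a constant time change. Evaporation and deposition were added in [GLLM]. The evaporation rate is written differently there; we take it proportional to $r_x$, the choice that matches their macroscopic equation.

Let $\theta_*=\beta\lim_{k\to\infty}V(k)/k\in(0,\infty]$ and $\Theta=(-\theta_*,\theta_*)$. Define
$$\lambda(\theta)=\log\sum_{k\in\mathbb Z}e^{\theta k-\beta V(k)},\qquad \nu_\theta(k)=e^{\theta k-\beta V(k)-\lambda(\theta)},\qquad m=\lambda'.$$
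The function $\lambda$ is finite exactly on $\Theta$ and tends to infinity at its ends, and $m:\Theta\to\mathbb R$ is a diffeomorphism. The surface tension $\sigma$ is the Legendre transform of $\lambda$, so $\sigma'=m^{-1}$.

### Previous work

For the solid-on-solid (SOS) model $V(k)=|k|$ in $d=1$, with heights of order $N$, Krug, Dobbs and Majaniemi [KDM] predicted the limit
$$\partial_th=-\partial_q^3\big[\sigma'(\partial_qh)\big].\tag{S}$$
Here $q\in\mathbb T^d$ denotes macroscopic position. Marzuola and Weare [MW] extended this prediction to other potentials. They also introduced a rough scaling, which for $V(k)=k^2$ has heights of order $N^2$. With the terms added by Gao, Liu, Lu and Marzuola [GLLM], the predicted limit is
$$\partial_th=\Delta u-\kappa u+\rho,\qquad u=e^{-b\Delta h},\qquad b=2\beta.\tag{R}$$
The equation studied in [GLLM] is the case $b=\kappa=\rho=1$.

These derivations are heuristic. Katsevich [K] analysed the local equilibrium of the rough scaling under numerically verified assumptions, and recorded that none of the limits had been proved. I know of no later proof.

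The closest rigorous results concern diffusions with real-valued heights. Nishikawa [N] treated the conservative Ginzburg–Landau interface model. Savu [S] treated a nongradient variant with quadratic potential and explicitly left the discrete SOS model open.

For (R) itself, global regular solutions are known for small data (see the appendix of [GLLM] and its references). For large data, $\Delta h$ must be allowed a singular part [LX, GLL]. The simulations in [MW] show spikes forming from smooth data.

### Results

Initial configurations are deterministic.

**Theorem 1 (rough scaling).** *Let $V(k)=k^2$, $d\ge1$, $\beta>0$ and $\kappa,\rho\ge0$. Put $h^N(t,q)=N^{-2}\eta_{\lfloor Nq\rfloor}(t)$, and assume only that $h^N(0)\to h_0$ in $L^2(\mathbb T^d)$. Let $(h,u)$ be the gradient-flow solution of (R) with initial value $h_0$, defined in Section 2. Then for every $T>0$ and every continuous $\phi$, in probability,*
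$$\|h^N(T)-h(T)\|_{L^2}\to0,\qquad \int_0^TN^{-d}\sum_x\phi(t,x/N)\,r_x(\eta(t))\,dt\to\int_0^T\!\!\int\phi u .$$

This solution is global. It satisfies (R) in distributions with $u=e^{-b(\Delta h)_{ac}}$, where $ac$ denotes the absolutely continuous part. It agrees with the smooth solution for as long as one exists.

**Theorem 2 (smooth scaling).** *Let $d=1$, $\beta>0$, $\kappa=\rho=0$, and let $V$ be any potential as above. Put $h^N(t,q)=N^{-1}\eta_{\lfloor Nq\rfloor}(t)$. Assume that $h^N(0)\to h_0$ in $L^2(\mathbb T)$ and $H(\eta(0))=O(N)$. Then for every $T>0$,*
$$E\|h^N(T)-h(T)\|_{L^2}^2\to0 .$$
*Here $h\in C([0,\infty);H^{-1})$ is the unique solution of (S) with initial value $h_0$ that is locally Lipschitz from $(0,\infty)$ to $H^{-1}$ and has $h(t)\in H^3$ for $t>0$.*

For SOS, $m(\theta)=\sinh\theta/(\cosh\beta-\cosh\theta)$, and every profile of bounded variation is allowed. We do not treat the rough scaling for nonquadratic $V$, or the smooth scaling for $d\ge2$.

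### Method

We estimate the distance to the limit in a Hilbert norm in which the equation is a contraction, as in Funaki–Spohn [FS] and [N]. Local equilibrium comes from entropy production, as in [GPV].

Each theorem needs a further idea. For Theorem 1, removing and adding a whole layer of atoms identifies the exponential law without any classification of Gibbs states. For Theorem 2, the drift is an order $1/N$ correction to local equilibrium. We compute it by an exact integration by parts along a mass-preserving field on configuration space. Neither proof uses a spectral gap or a two-block estimate.

## 2. The limit equations

We refer to the two settings as case R and case S, and write $\tilde f=f-\int f$. Define a Hilbert space $\mathcal H$ of mean-zero distributions, and an energy on its smooth elements:

- Case R: $\mathcal H\subset L^2$, $\ \langle f,g\rangle=\int f\,(-\Delta)(\kappa-\Delta)^{-1}g$, $\ \Phi(f)=b^{-1}\int e^{-b\Delta f}$.
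- Case S: $\mathcal H\subset H^{-1}$, $\ \langle f,g\rangle=\int f\,(-\Delta)^{-1}g$, $\ \Phi(f)=\int\sigma(f')$.

Let $J_\varepsilon=e^{\varepsilon\Delta}$. By Jensen's inequality, $\Phi(J_\varepsilon f)$ increases as $\varepsilon\downarrow0$. Extend $\Phi$ to $\mathcal H$ by $\Phi(f)=\sup_\varepsilon\Phi(J_\varepsilon f)$. It is convex, lower semicontinuous, bounded below and densely defined.

For such a functional, [B, Théorèmes 3.1–3.2] gives a unique $\tilde h\in C([0,\infty);\mathcal H)$, Lipschitz on $[\tau,\infty)$ for each $\tau>0$, with $\tilde h(0)=\tilde h_0$ and $-\partial_t\tilde h\in\partial\Phi(\tilde h)$ for a.e. $t$. That is,
$$\Phi(\tilde h)-\Phi(f)-\langle f-\tilde h,\partial_t\tilde h\rangle\le0\qquad\text{for all }f\in\mathcal H.\tag{1}$$
Moreover $\partial\Phi(\tilde h(t))\neq\emptyset$ for every $t>0$. Taking $f=0$ shows that $\Phi(\tilde h)\in L^1(0,T)$. For (R) with $\kappa=\rho=0$, the gradient-flow formulation is due to [GLL].

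### Case R

Suppose $\Phi(f)<\infty$. The functions $\Delta J_\varepsilon f$ have mean zero, and their negative parts are bounded in $L^2$. Hence $\Delta f$ is a finite measure with nonnegative singular part.

Put $u_f=e^{-b(\Delta f)_{ac}}$. Then $e^{-b\Delta J_\varepsilon f}\to u_f$ a.e., so $u_f\in L^1$ by Fatou's lemma. Jensen's inequality gives $e^{-b\Delta J_\varepsilon f}\le J_\varepsilon u_f$. Therefore
$$e^{-b\Delta J_\varepsilon f}\to u_f\ \text{ in }L^1,\qquad \Phi(f)=b^{-1}\int u_f.\tag{2}$$

The *gradient-flow solution* is
$$u(t)=u_{\tilde h(t)},\qquad h(t)=\tilde h(t)+\int h_0+\int_0^t\Big(\rho-\kappa\int u\Big)ds .$$
Take $f=\tilde h\pm s\phi$ in (1), with $\phi\in\mathcal H$ smooth, and let $s\to0$. This gives $\langle\partial_t\tilde h,\phi\rangle=\int u\Delta\phi$, so (R) holds in distributions.

Conversely, by convexity a smooth solution of (R) satisfies (1) for smooth $f$, and hence for all $f$. It therefore equals $h$.

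### Case S

**Lemma 3.** *The domain of $\partial\Phi$ is $\mathcal H\cap H^3$, and $\partial\Phi(f)=\{(\sigma'(f'))'''\}$.*

*Proof.* For $f\in\mathcal H\cap H^3$, convexity of $\sigma$ gives $\mathcal Af:=(\sigma'(f'))'''\in\partial\Phi(f)$. Since $\partial\Phi$ is monotone, it suffices to solve $f+\mathcal Af=g$ for each $g\in\mathcal H$.

By the direct method, the functional
$$\int\Big(\tfrac12(\theta'')^2+\lambda(\theta)+g\,\theta'\Big)$$
has a minimizer $\theta\in H^2(\mathbb T)$. Comparing it with $(1-s)\theta$ and using Fatou's lemma gives $\int\theta\,m(\theta)<\infty$.

Suppose $|\theta(q_0)|=\theta_*<\infty$. As $\theta$ is Lipschitz, $|\theta(q)|\ge\theta_*-C|q-q_0|$. But $m(\theta_*-Cs)$ is not integrable at $s=0$, because $\lambda(\theta_*-)=\infty$. This is a contradiction, so $\max|\theta|<\theta_*$.

The Euler–Lagrange equation $\theta''''+m(\theta)=g'$ therefore holds. The function $f=g-\theta'''$ satisfies $f'=m(\theta)\in H^2$ and $f+\mathcal Af=g$. ∎

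Thus $h=\tilde h+\int h_0$ is the solution described in Theorem 2.

### Test profiles

A *test profile* is a mean-zero function $g(t,q)$ that is Lipschitz from $[0,T]$ into $C^n(\mathbb T^d)$ for every $n$. Given $h^\infty\in L^2(0,T;\mathcal H)$, put
$$\mathcal E(g)=\int_0^T\big[\Phi(g)-\Phi(h^\infty)-\langle h^\infty-g,\partial_tg\rangle\big]dt .$$
The profiles $g_{\varepsilon,\tau}(t)=J_\varepsilon\tilde h(t+\tau)$ are test profiles. Since $\Phi\circ J_\varepsilon\le\Phi$ and $J_\varepsilon\to I$ strongly, (1) gives
$$\limsup_{\varepsilon\to0}\mathcal E(g_{\varepsilon,\tau})\le0\qquad\text{for every }\tau>0.\tag{3}$$
Below, $h^\infty$ will be a weak $L^2$ limit point of $E\tilde h^N$. We pass to subsequences freely, since the final limits do not depend on them.

## 3. Entropy production and local limits

We work on $\Omega=\mathbb Z^\Lambda/\mathbb Z\mathbf 1$, the surfaces modulo constants. Let $\pi=e^{-\beta H}/Z$ be the Gibbs probability measure. Keeping only the edges of a spanning tree shows $1\le Z\le C^{N^d}$.

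Let $P_t=f_t\pi$ be the law of $\eta(t)$. Suppressing $t$, define
$$Q_x(\xi)=\pi(\xi)f(\xi+e_x),\qquad D(\xi)=\sum_{\{x,y\}:\,x\sim y}\Big(\sqrt{Q_x(\xi)}-\sqrt{Q_y(\xi)}\Big)^2 .$$
Since $\pi(\eta)r_x(\eta)=\pi(\eta-e_x)$, the total jump rate is $\pi$-integrable, and
$$\sum_\xi Q_x(\xi)F(\xi)=E[r_x(\eta)F(\eta-e_x)].\tag{4}$$
Non-explosion is assumed in this section and verified in Sections 4 and 5.

**Lemma 4.**
$$4N^4\int_0^T\sum_\xi D\,dt\le\beta H(\eta(0))+CN^d+N^2\int_0^T\sum_x(\kappa+\rho\,Er_x)\,dt .$$

*Proof.* Let $\Omega_n$ be the finite set of states reachable from $\eta(0)$ in at most $n$ jumps, and kill the chain when it leaves $\Omega_n$. Its density $f^n$ is positive on $\Omega_n$ for $t>0$, and $f^n\uparrow f$.

Put $S=\sum_{\Omega_n}\pi(f^n\log f^n-f^n+1)\ge0$. Then $S(0)\le\beta H(\eta(0))+\log Z$. A jump $\eta\to\eta'$ inside $\Omega_n$, with rate $c$, contributes $c\,\pi(\eta)f^n(\eta)\log(f^n(\eta')/f^n(\eta))$ to $S'$.

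Pair each hop with its reverse and use $(s-s')\log(s/s')\ge4(\sqrt s-\sqrt{s'})^2$. The hops contribute at most $-4N^4$ times the part of $\sum D$ that comes from pairs in $\Omega_n$, computed with $f^n$.

By $\log s\le s$, evaporation at $x$ contributes at most $\kappa N^2$, and deposition at $x$ at most $\rho N^2Er_x$.

If $k_n$ is the killing rate, killing contributes $-\sum_{\Omega_n} k_n\pi f^n\log f^n\le\sum_{\Omega_n} k_n\pi$. This tends to zero by dominated convergence. Integrate in time and apply Fatou's lemma. ∎

The local variables are $w_x=(\Delta_1\eta)_x=\sum_{y\sim x}(\eta_y-\eta_x)$ in case R, and $w_x=\eta_x-\eta_{x-1}$ in case S.

Under $\mathbb P_N$, choose $t\in[0,T]$ and $x\in\Lambda$ uniformly and independently of the process. Set $q=x/N$ and $W=(w_{x+y}(t))_{y\in\mathbb Z^d}$.

For finite $B\subset\mathbb Z^d$, removing one atom at each site of $B$ induces a bijection $R_B$ on the arrays $W$. It changes finitely many coordinates. The weight $r_B=e^{-\beta[H(\eta-1_B)-H(\eta)]}$ is a local function of $W$.

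**Lemma 5.** *Suppose that $\sup_N\mathbb E_N|W_0|<\infty$, that $r_0$ is uniformly integrable, and that $N^{-d}\int_0^T\sum D\,dt\to0$. Along a subsequence, $(t,q,W)$ converges to a law $\mathbb P$ that is invariant under shifts of $W$. The limit $U$ of the averages of $r_y$ over large cubes satisfies $0<U<\infty$ a.s. For every finite $B$ and measurable $F\ge0$,*
$$\mathbb E\big[U^{-|B|}\,r_B\,F(t,q,R_BW)\big]=\mathbb E\,F(t,q,W).\tag{5}$$

This is an analogue of the Georgii–Nguyen–Zessin equation for point processes.

*Proof.* Tightness and shift invariance are immediate. The averages of $r_y$ converge a.s. and in $L^1$ by the ergodic theorem. We define $U$ everywhere as their upper limit, so that $U\circ R_B=U$.

Let $F$ be bounded, continuous and local in $W$, and let $y\sim y'$. By (4) and Cauchy–Schwarz,
$$\big|\mathbb E_N[r_y\,F\circ R_y]-\mathbb E_N[r_{y'}\,F\circ R_{y'}]\big|\le C\|F\|_\infty\Big(\mathbb E_Nr_0\cdot N^{-d}\int_0^T\sum D\,dt\Big)^{1/2}\to0 .$$
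By uniform integrability, $\mathbb E[r_y\,F\circ R_y]$ does not depend on $y$. For all but finitely many $y$ we have $F\circ R_y=F$. Averaging over $y$ therefore gives
$$\mathbb E[r_y\,F\circ R_y]=\mathbb E[UF].$$
Both sides are integrals of $F$ against finite measures, so the identity holds for all measurable $F\ge0$. Taking $F=1_{\{U=0\}}$ shows $U>0$. Replacing $F$ by $F/U$ gives (5) for one site. The general case follows by induction, since $r_y\cdot(r_B\circ R_y)=r_{B\cup\{y\}}$ for $y\notin B$. ∎

## 4. Proof of Theorem 1

Here $r_x=e^{-b(w_x+d)}$. More generally, if $|\partial B|$ counts the edges leaving $B$, then
$$r_B=\exp\Big(-b\sum_BW_y-\beta|\partial B|\Big),\qquad \sum_B(R_BW)_y=\sum_BW_y+|\partial B|.\tag{6}$$

**Step 1: the drift of the distance.** Let $\mathsf K=-\Delta_1(\kappa N^{-2}-\Delta_1)^{-1}$ on mean-zero lattice functions, and set $\mathsf K\mathbf 1=0$. Its other eigenvalues lie in $[c,1]$, with $c>0$ independent of $N$. For a test profile $g$ put
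$$g^N_x=N^2g(t,x/N),\qquad \zeta=\eta-g^N,\qquad X=\tfrac12N^{-d-4}\,\zeta\cdot\mathsf K\zeta .$$

We have $\mathcal L\eta=N^4(\Delta_1-\kappa N^{-2})r+\rho N^2$ and $\mathsf K(\Delta_1-\kappa N^{-2})=\Delta_1$. So the terms of $\mathcal LX$ that are linear in the jumps equal $N^{-d}\sum_xr_x(\Delta_1\zeta)_x$. The quadratic terms equal
$$N^{-d}\sum_xr_x\Big[\sum_{y\sim x}(\mathsf K_{xx}-\mathsf K_{xy})+\tfrac12\kappa N^{-2}\mathsf K_{xx}\Big]+\tfrac12\rho N^{-2}\mathsf K_{00}.$$
The diagonal entries of the same operator identity show that the bracket is at most $2d$. Hence
$$\mathcal LX\le N^{-d}\sum_xr_x\big(w_x+2d-(\Delta_1g^N)_x\big)+\rho N^{-2}.\tag{7}$$
Since $(\Delta_1g^N)_x=\Delta g(t,x/N)+O(N^{-2})$, each summand is bounded above uniformly in $\eta$ and $N$.

**Step 2: a priori bounds.** For $g=0$, (7) gives $\mathcal LX\le C-\frac12N^{-d}\sum r_xw_x^-$. The sublevel sets of $X$ in $\Omega$ are finite, so the chain does not explode. Dynkin's formula, stopped on these sets, and Fatou's lemma give
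$$\sup_{t\le T}E\|\tilde h^N(t)\|_{L^2}^2+\mathbb E_N[r_0W_0^-]\le C.\tag{8}$$
Thus $r_0$ and $W_0^-$ are uniformly integrable. Because $\sum w_x=0$, we also have $\mathbb E_N|W_0|=2\mathbb E_NW_0^-\le C$.

The quantity $N^{-d-4}H(\eta(0))$ is the sum of the squared $L^2$ distances between $h^N(0)$ and its $d$ coordinate translates by $1/N$. It tends to zero because $h^N(0)$ converges strongly. Lemma 4 now gives $N^{-d}\int\sum D\to0$, so Lemma 5 applies.

**Step 3: the exponential law.** Let $M$ be the ergodic average of the $W_y$. We claim that
$$U=e^{-bM}\ \text{ a.s.},\qquad \mathbb E[r_0(W_0+2d)]=\mathbb E[UM].\tag{9}$$
Apply (5) first with $F=1$, and then with $F=U^{|B|}/(r_B\circ R_B^{-1})$. By (6), for both signs,
$$\mathbb E\exp\Big(\pm\sum_{y\in B}(\log U+bW_y)\Big)=e^{\beta|\partial B|}.$$
Consequently
$$\mathbb P\Big(\Big|\log U+\frac b{|B|}\sum_BW_y\Big|>\varepsilon\Big)\le2e^{\beta|\partial B|-\varepsilon|B|}.$$
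Letting $B$ run through large cubes proves the first claim.

By (5) and (8), $\mathbb E[U|W_0|]=\mathbb E[r_0|W_0+2d|]<\infty$. So (5) also gives $\mathbb E[r_0(W_0+2d)]=\mathbb E[UW_0]$. This equals $\mathbb E[UM]$ because $U$ is shift invariant.

**Step 4: the energy of the limit.** Let $\phi(t,q)\ge0$ be smooth. Summation by parts and uniform integrability of $W_0^-$ give
$$\frac1T\iint h^\infty\Delta\phi=\lim\mathbb E_N[\phi W_0]\ge\mathbb E[\phi M].$$
Thus $\Delta h^\infty\ge\mathbb E[M\mid t,q]$ as distributions. Apply $J_\varepsilon$, use Jensen's inequality and (9), and let $\varepsilon\to0$. We obtain
$$\int_0^T\Phi(h^\infty)\,dt\le\frac Tb\,\mathbb EU.\tag{10}$$

**Step 5: comparison.** Put $v=e^{-b\Delta g}$. Since the summands in (7) are bounded above, the stopping argument of Step 2 applies to any test profile. For the same reason we may take upper limits under convergence in law. Also
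$$\int_0^T E\,\partial_tX\,dt\to-\int_0^T\langle h^\infty-g,\partial_tg\rangle\,dt,$$
because the Fourier multipliers of $\mathsf K$ are bounded and converge to those of the inner product. By (9),
$$\limsup_N\big(EX(T)-X(0)\big)\le T\,\mathbb E[U(M-\Delta g)]-\int_0^T\langle h^\infty-g,\partial_tg\rangle\,dt .$$
Now
$$bU(M-\Delta g)=U\log(v/U)\le v-U-(\sqrt v-\sqrt U)^2 .$$
Together with (10), this yields
$$\limsup_NE\|\tilde h^N(T)-g(T)\|_{L^2}^2+\mathbb E(\sqrt U-\sqrt v)^2\le C\|\tilde h_0-g(0)\|_{L^2}^2+C\,\mathcal E(g)^+,$$
with $C$ independent of $g$.

Take $g=g_{\varepsilon,\tau}$, and let $\varepsilon\to0$ and then $\tau\to0$. The right side tends to zero by (3), and $v\to u$ in $L^1$ by (2). Hence
$$E\|\tilde h^N(T)-\tilde h(T)\|^2_{L^2}\to0,\qquad U=u(t,q)\ \text{ a.s.}$$

**Step 6: the rates and the mean height.** Let $\phi$ and $v$ be any continuous functions. Replace $r_x$ by its average over a fixed cube, let $N\to\infty$, and then enlarge the cube. This gives
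$$\limsup_NE\Big|\int_0^TN^{-d}\sum_x\phi\,(r_x-v)\,dt\Big|\le T\|\phi\|_\infty\,\mathbb E|U-v|=\|\phi\|_\infty\|u-v\|_{L^1}.$$
Letting $v\to u$ in $L^1$ proves convergence of the rates.

Finally, $\int h^N$ has drift $\rho-\kappa N^{-d}\sum r_x$, and its martingale part has variance $O(N^{-d-2})$. So $\int h^N(T)\to\int h(T)$ in probability. ∎

## 5. Proof of Theorem 2

Now $w_x=\eta_x-\eta_{x-1}$. The map $R_x$ lowers $w_x$ by one and raises $w_{x+1}$ by one. With $a(k)=e^{\beta[V(k)-V(k-1)]}$,
$$r_x=a(w_x)\,a(-w_{x+1}),\qquad a(k)\,a(1-k)=1 .$$
A bar denotes the average over $x\in\Lambda$. Put $Y=1+H/N$, so that $\overline{|w|}\le CY$, and let $Q^*=\max_xQ_x$.

### 5.1 A priori bounds and local equilibrium

The minimal chain is reversible with respect to $\pi$. Hence $f_t\le1/\pi(\eta(0))$, and
$$P_t\le e^{CN}\pi,\qquad Q^*\le e^{CN}\pi.\tag{11}$$
In particular the expected number of jumps in $[0,T]$ is finite, so there is no explosion. Lemma 4 gives
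$$\int_0^T\sum_\xi D\,dt\le CN^{-3}.\tag{12}$$

Since $\sum_\Omega e^{-\beta H/2}\le C^N$, there is a constant $Y_0$ such that $e^{CN}\sum_{Y>Y_0}\pi Y^n\le C_ne^{-N}$ for every $n$. So $Y$ has bounded moments under $P_t$, and $Y\le Y_0$ with probability tending to one.

Suppose $Y(\xi)\le Y_0$. At least half of the sites $y$ then satisfy $|w_y|+|w_{y+1}|\le C$. At these sites $Q_y(\xi)\le CP_t(\xi+e_y)$. Moreover $Q^*\le2Q_y+2ND$ for every $y$. Average over these sites and use (12). For bounded $F\ge0$ we get
$$\int_0^T\sum_\xi Q^*Y^nF\,dt\le C_n\,\mathbb E_N\big[\max_yF(\eta-e_y)\big]+C_nN^{-2}\|F\|_\infty.\tag{13}$$

By (4), and (13) with $F=1$, we have $\mathbb E_N[r_0;\,|W_0|+|W_1|>K+2]\le C/K$. Thus $r_0$ is uniformly integrable, and Lemma 5 applies.

**Lemma 6.** *Under $\mathbb P$ there is a random $\theta\in\Theta$ such that, given $(t,q,\theta)$, the $W_y$ are independent with law $\nu_\theta$.*

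*Proof.* For $B=\{0,\dots,n-1\}$ we have $r_B=a(W_0)a(-W_n)$, and $R_B$ changes only $W_0$ and $W_n$, each by one.

Take $F=1\{U>1,\ |W_0|\le K,\ |W_n|\le K\}$ in (5). The left side tends to zero as $n\to\infty$. So $\mathbb P(U>1)\le2\mathbb P(|W_0|>K)$ for every $K$, and $U\le1$.

Taking $F=1$ gives $\mathbb E[U^{-n}a(W_0)a(-W_n)]=1$. As $(W_0,W_n)$ is tight, this excludes $U<1$. Hence $U=1$.

Now (5) for single sites says that, given $(t,q)$, the probability of a word $(k_1,\dots,k_n)$, multiplied by $e^{\beta\sum V(k_i)}$, depends only on $\sum k_i$. So $W$ is conditionally exchangeable. By de Finetti's theorem it is i.i.d. given $(t,q)$ and its empirical law $\nu$.

The law $\nu$ is unchanged by $R_0$, so (5) holds conditionally on $\nu$. For $\omega(k)=\nu(k)e^{\beta V(k)}$ it reads
$$\omega(j+1)\,\omega(k)=\omega(j)\,\omega(k+1)\qquad\text{for all }j,k.$$
The case $j=k-1$ shows that $\omega$ is everywhere positive. Hence $\omega$ is geometric, and $\nu=\nu_\theta$ for some $\theta\in\Theta$. ∎

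If $\theta_*<\infty$, slopes might concentrate. Along a further subsequence put
$$s=\theta_*\big(\lim\mathbb E_N|W_0|-\mathbb E|W_0|\big)\ge0 .$$
If $\theta_*=\infty$, the energy bound makes $W_0$ uniformly integrable, and we put $s=0$. We claim that
$$\int_0^T\Phi(h^\infty)\,dt\le T\big(\mathbb E\,\sigma(m(\theta))+s\big).\tag{14}$$

Indeed, $-\iint h^\infty\partial_q\phi=T\lim\mathbb E_N[\phi W_0]$ for smooth $\phi$. Truncating $W_0$ shows that
$$\partial_qh^\infty=\mathbb E[m(\theta)\mid t,q]+\varsigma,$$
where $\varsigma$ is a signed measure of total variation at most $Ts/\theta_*$. In particular $\varsigma=0$ if $\theta_*=\infty$. Apply $J_\varepsilon$, use $|\sigma'|\le\theta_*$ and Jensen's inequality, and let $\varepsilon\to0$. This proves (14).

### 5.2 Local fluxes

Call a bounded function $G(w_0,\dots,w_{L-1})$ *admissible* if there are bounded functions $\Gamma^i(w_0,\dots,w_L)$, $0\le i<L$, such that
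$$G(w_0,\dots,w_{L-1})-G(w_1,\dots,w_L)=\sum_i\big(r_i\,\Gamma^i\circ R_i-\Gamma^i\big).\tag{15}$$
Admissible functions form a vector space. Let $E_\theta$ denote expectation for i.i.d. slopes with law $\nu_\theta$. Write $\hat G(\theta)=E_\theta G$ and $\Gamma=\sum_i\Gamma^i$.

Let $\varpi=e^{-\beta\sum_{0}^LV(w_i)}$, and let $G_1=G(w_1,\dots,w_L)$. Then (15) is equivalent to
$$\sum_{\mathbb Z^{L+1}}\varpi\,(G-G_1)\,\phi=\sum_i\sum_{\mathbb Z^{L+1}}\varpi\,\Gamma^i\,(\phi\circ R_i^{-1}-\phi)\tag{16}$$
for all finitely supported $\phi$. By absolute convergence we may take $\phi=(w_0+\dots+w_i)\,e^{\theta\sum_0^L w_j}$. This gives
$$E_\theta\Gamma^i=\operatorname{Cov}_\theta(G,w_i),\qquad E_\theta\Gamma=\hat G'(\theta).\tag{17}$$

**Lemma 7.** *The indicator of any word $k=(k_0,\dots,k_{L-1})$ is admissible, with $|\Gamma^i|\le1$.*

*Proof.* The left side of (16) is $\sum_{n\in\mathbb Z}\varpi(k,n)[\phi(k,n)-\phi(n,k)]$.

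Join $(n,k)$ to $(k,n)$ by moving $n$ to the right through $L$ adjacent transpositions. Carry out the transposition of coordinates $i,i+1$ by unit steps, all equal to $R_i$ or all equal to $R_i^{-1}$. By convexity of $V$, we have $\varpi\ge\varpi(k,n)$ along this path. Paths for different $n$ are disjoint, since their coordinate sums differ.

Telescoping gives (16). If the path for $n$ uses the edge between $w$ and $R_i^{-1}w$, then $\Gamma^i(w)=\pm\varpi(k,n)/\varpi(w)$. If no path uses that edge, then $\Gamma^i(w)=0$. ∎

If $\theta_*=\infty$, put $G^*=0$. Otherwise $a$ is bounded, and we put
$$G^*(w_0)=\theta_*\frac{a(w_0)-a(-w_0)}{2\sinh\theta_*},\qquad\text{so that}\quad \hat G^*(\theta)=\theta_*\frac{\sinh\theta}{\sinh\theta_*},\quad G^*(\pm\infty)=\pm\theta_* .$$
This function is admissible: (15) holds for $a(w_0)$ with $\Gamma^0=a(w_1)$, and for $-a(-w_0)$ with $\Gamma^0=a(-w_0)$.

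**Lemma 8.** *There are numbers $\epsilon_n\to0$, functions $\vartheta_n$ on $\Theta$, and admissible functions $G_n$ with the following properties.*

1. *$\vartheta_n(\theta)$ lies between $0$ and $\theta$, and $\vartheta_n(\theta)\to\theta$.*
2. *$|\hat G_n-\vartheta_n|\le\epsilon_n$ and $|\hat G_n'-1|\le\epsilon_n(1+|m|)$ on $\Theta$.*
3. *$w_0\,(G_n-G^*)$ is bounded for each $n$.*

*Proof.* Set $\vartheta_n=\hat G^*+\chi_n\cdot(\theta-\hat G^*)$, with cutoffs $\chi_n\in C_c^\infty(\Theta;[0,1])$ chosen as follows.

- If $\theta_*=\infty$, then $\chi_n=1$ on $[-n,n]$, $\chi_n=0$ off $[-2n,2n]$, and $|\chi_n'|\le2/n$.
- If $\theta_*<\infty$, then $\chi_n=1$ for $|\theta|\le\theta_*-2/n$, and $|\chi_n'|\le2n$.

Property 1 holds, by convexity of $\sinh$ on $[0,\infty)$ in the second case. The derivatives $\vartheta_n'$ are uniformly bounded; in the second case this is because $\theta-\hat G^*$ is Lipschitz and vanishes at $\pm\theta_*$. Since $|m|\to\infty$ at the ends of $\Theta$, we get $\sup|\vartheta_n'-1|/(1+|m|)\to0$.

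Let $p_k(\theta)=\nu_\theta(k)$. Since $\theta=\log(p_1/p_0)+\beta V(1)$, the compactly supported function $\vartheta_n-\hat G^*$ can be written as $F(p_0,p_1)$, with $F$ smooth on $[0,1]^2$ and zero near the axes.

Approximate $F$ in $C^1$ by polynomials without constant term. Each monomial $p_0^ip_1^j$ is the expectation of a word indicator. Also $|p_k'|\le1$, by Lemma 7 and (17). So finite combinations of word indicators have expectations that approximate $\vartheta_n-\hat G^*$ uniformly, together with the first derivative. Adding $G^*$ gives $G_n$. ∎

### 5.3 The main inequality

Fix a test profile $g$, and write $g'=\partial_qg$. Let $\varphi_x(t,\xi)$ be $\xi_x/N-g(t,x/N)$ minus its spatial average. Then
$$N(\varphi_x-\varphi_{x-1})=w_x-g'(t,x/N)+O(1/N).$$
The supremum and the total variation of $\varphi$ are at most $CY$.

**Proposition 9.**
$$\liminf_N\int_0^T\sum_\xi\sum_xQ_x\varphi_x\,dt\ge\int_0^T\big[\Phi(h^\infty)-\Phi(g)\big]dt .$$

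*Proof.* Fix $G=G_n$ and $\epsilon=\epsilon_n$, with $n$ large. Constants $C$ may depend on $g$ but not on $n$. Terms $O(\cdot)$ and $o(1)$ may depend on both. A subscript $x$ on $G$ or $\Gamma^i$ means evaluation at $(w_x,w_{x+1},\dots)$. Define
$$\psi_x=\frac1N\sum_{x'}(\varphi_x-\varphi_{x'})\Gamma_{x'}=\bar\Gamma\varphi_x-\overline{\varphi\Gamma},\qquad v_y=\sum_i\psi_{y-i}\,\Gamma^i_{y-i}.$$
By antisymmetry, for every configuration,
$$\sum_yv_y=\sum_x\psi_x\Gamma_x=0.\tag{18}$$
We first show that $\varphi$ may be replaced by $v$, and then evaluate $\sum Q_yv_y$.

*Step 1: the average flux is close to one.* Let $\delta=\max_I|N^{-1}\sum_{x\in I}(\Gamma_x-1)|$, where $I$ ranges over intervals in $\{1,\dots,N\}$. Let a superscript $(\ell)$ denote an average over $\ell$ consecutive sites. Then
$$\delta\le\overline{|\Gamma^{(\ell)}-1|}+O(\ell/N).$$
By Lemmas 6 and 8, (17), and the law of large numbers,
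$$\lim_{\ell\to\infty}\lim_{N\to\infty}\mathbb E_N\Big(|\Gamma^{(\ell)}-1|-\epsilon\big(1+|W|^{(\ell)}\big)\Big)^+=0 .$$
Since $Y\le Y_0$ with probability tending to one,
$$\mathbb P_N(\delta>C\epsilon)\to0.\tag{19}$$
For fixed $G$, the variable $\delta$ is bounded, and it changes by $O(1/N)$ when one atom is removed.

*Step 2: replacement.* Put $A_y=N^{-1}\sum_{x=1}^y(\varphi_x-v_x)$. This is periodic in $y$, by (18). Replacing $v_x$ by $\psi_x\Gamma_x$ changes $A_y$ by $O(Y/N)$. Moreover
$$\psi_x\Gamma_x-\varphi_x=\psi_x(\Gamma_x-1)+(\bar\Gamma-1)\varphi_x-\overline{\varphi(\Gamma-1)} .$$
Abel summation and the variation bound on $\varphi$ give
$$\|A\|_\infty\le CY(\delta+\delta^2)+O(Y/N).$$
Another summation by parts gives
$$\Big|\sum_yQ_y(\varphi_y-v_y)\Big|=N\Big|\sum_y(Q_y-Q_{y+1})A_y\Big|\le2\|A\|_\infty\sqrt{Q^*}\,\sqrt{N^3D}.$$
By Cauchy–Schwarz, (12), (13) and (19),
$$\limsup_N\Big|\int_0^T\sum_\xi\sum_yQ_y(\varphi_y-v_y)\,dt\Big|\le C\epsilon.\tag{20}$$

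*Step 3: integration by parts.* By (4), (15) and (18), we have the exact identity
$$\sum_{\xi,y}Q_yv_y=E\sum_x\psi_x(G_x-G_{x+1})-\sum_{\xi,x,i}Q_{x+i}(\xi)\,\Gamma^i_x(\xi)\big[\psi_x(\xi+e_{x+i})-\psi_x(\xi)\big].$$
The first term equals $E\big[\bar\Gamma\cdot\overline{G\,(w-g')}\big]+O(1/N)$.

For the second, adding an atom at $x+i$ changes $\varphi_x-\varphi_{x'}$ by $(1_{i=0}-1_{x'=x+i})/N$. It changes $\Gamma_{x'}$ only when $|x'-x|\le L$. Therefore
$$\psi_x(\xi+e_{x+i})-\psi_x(\xi)=\frac{1_{i=0}}N\,\bar\Gamma(\xi)+O\Big(N^{-2}\Big(1+\sum_{|y-x|\le L}|w_y|\Big)\Big).$$
After summation and time integration, the error is $O(1/N)$ by (13). Removing an atom changes $\bar\Gamma$ by $O(1/N)$. Using (4) again,
$$\frac1T\int_0^T\sum_{\xi,y}Q_yv_y\,dt=\mathbb E_N[\bar\Gamma\,\bar\Xi]+o(1),\qquad \Xi_x=G_x\,(w_x-g')-r_x\,\Gamma^0_x\circ R_x.\tag{21}$$

*Step 4: passage to the limit.* We have $E_\theta[r_0\,\Gamma^0\circ R_0]=E_\theta\Gamma^0$. By (17) the covariance terms cancel, leaving
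$$\hat\Xi:=E_\theta\Xi_0=\hat G(\theta)\,(m(\theta)-g').$$

By Lemma 8(3), $\Xi_0$ is uniformly integrable if $\theta_*=\infty$, and $\Xi_0-\theta_*|W_0|$ is uniformly integrable if $\theta_*<\infty$. In both cases $\Xi_0^-$ is uniformly integrable, and
$$\lim_N\mathbb E_N\bar\Xi=\mathbb E\hat\Xi+s .$$
The inequality $(\bar\Xi)^-\le\overline{(\Xi^{(\ell)})^-}$ and the ergodic theorem give $\limsup_N\mathbb E_N(\bar\Xi)^-\le\mathbb E\hat\Xi^-$.

The variable $\bar\Xi=O(Y+\bar r)$ is uniformly integrable, and $|\bar\Gamma-1|\le\delta$. So (19) and the identity $|\bar\Xi|=\bar\Xi+2(\bar\Xi)^-$ imply
$$\liminf_N\mathbb E_N[\bar\Gamma\,\bar\Xi]\ge(1-C\epsilon)(\mathbb E\hat\Xi+s)-2C\epsilon\,\mathbb E\hat\Xi^-.\tag{22}$$

Finally let $n\to\infty$. By convexity of $\sigma$,
$$\theta\,(m(\theta)-g')\ge\sigma(m(\theta))-\sigma(g')\ge-C .$$
By Lemma 8, $\hat\Xi\to\theta\,(m(\theta)-g')$ pointwise, and $\hat\Xi\ge-C(1+|m(\theta)|)$. This lower bound is integrable, since $\mathbb E|m(\theta)|\le\mathbb E|W_0|$. Fatou's lemma and (20)–(22) show that the left side of the proposition is at least
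$$T\big(\mathbb E\,\sigma(m(\theta))+s\big)-\int_0^T\Phi(g)\,dt .$$
Now apply (14). ∎

### 5.4 Conclusion

Put $X=\frac12N^{-3}\,\varphi\cdot(-\Delta_1)^{-1}\varphi$. Comparing discrete and continuous primitives gives
$$2X=\|\tilde h^N-g\|_{\mathcal H}^2+O(Y^2/N).$$
Also
$$X(\xi+e_x)=X(\xi)+N^{-4}\big((-\Delta_1)^{-1}\varphi\big)_x+c_N,$$
where $c_N$ does not depend on $x$. Hence, by (4),
$$E\,\mathcal LX=N^4\sum_{\xi,x}Q_x(\xi)\sum_{y\sim x}\big[X(\xi+e_y)-X(\xi+e_x)\big]=-\sum_{\xi,x}Q_x\varphi_x .$$
All these sums converge absolutely by (11), uniformly in $t$, so Dynkin's formula applies.

As in Section 4, $\int E\,\partial_tX\,dt\to-\int\langle h^\infty-g,\partial_tg\rangle\,dt$. Proposition 9 therefore gives
$$\limsup_NE\|\tilde h^N(T)-g(T)\|_{\mathcal H}^2\le\|\tilde h_0-g(0)\|_{\mathcal H}^2+2\,\mathcal E(g).$$
Take $g=g_{\varepsilon,\tau}$, and let $\varepsilon\to0$ and then $\tau\to0$. By (3), $E\|\tilde h^N(T)-\tilde h(T)\|_{\mathcal H}^2\to0$.

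The total variation of $h^N(T)$ is at most $CY$. So its Fourier modes above $K$ have expected squared $L^2$ norm at most $C/K$, uniformly in $N$. This upgrades the convergence to $L^2$. The mean height is conserved, and Theorem 2 follows. ∎
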